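\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Thin one-phase cones and almost minimizers]{Thin one-phase cones in dimension three and the regularity of almost minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimal cones for the thin one-phase functional in $\R^{3+1}$ are trivial. This lowers the bound on the dimension of the singular set from $n-3$ to $n-4$, for minimizers as well as for almost minimizers. We also show that the regular part of the free boundary of an almost minimizer with exponent $\beta\in(0,2)$ is of class $C^{1,\beta/2}$, and that this is optimal.
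\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the free boundary
$$F(u):=\p_{\R^n}\{x:\ u(x,0)>0\}$$
of minimizers and almost minimizers of the thin one-phase energy
\begin{equation}\label{E}
E(u,\Omega):=\int_\Omega|\nabla u|^2\,dX+\frac\pi2\,\mathcal H^n(\{(x,0)\in\Omega:\ u(x,0)>0\}),
\end{equation}
where $X=(x,y)\in\R^n\times\R$. The factor $\pi/2$ can be removed by multiplying $u$ by a constant. With this normalization the functions
$$U(x\cdot\nu+b,y),\qquad U(t,y):=\operatorname{Re}\sqrt{t+i|y|},\quad |\nu|=1,\quad b\in\R,$$
are global minimizers. A {\it minimal cone} is a nonzero global minimizer which is homogeneous of degree $1/2$. It is {\it trivial} if it has the form $U(x\cdot\nu,y)$.

The functional \eqref{E} goes back to Caffarelli, Roquejoffre and Sire \cite{CRS}. De Silva and Roquejoffre \cite{DR} proved that flat free boundaries are $C^{1,\alpha}$. De Silva and Savin \cite{DS1,DS2} showed that they are smooth and that minimal cones are trivial when $n=2$, so that the singular set of a minimizer has dimension at most $n-3$. In \cite{DS} they obtained the same bound for almost minimizers, with $C^{1,\alpha}$ regularity elsewhere for a small $\alpha(\beta,n)$. For other powers of the Laplacian see \cite{EKPSS,AS}.

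For the classical one-phase problem, minimal cones are trivial up to dimension $6$ \cite{CJK,JS,O}, and not in dimension $7$ \cite{DJ}. Fern\'andez-Real and Ros-Oton \cite{FR} conjectured that stable cones of the thin problem are also trivial for $n\le6$, and proved it for axially symmetric cones when $n\le5$. To our knowledge, no dimension $n\ge3$ had been settled without symmetry assumptions, even for minimizers. Our first result is the following.

\begin{thm}\label{cone}
If $n=3$, every minimal cone is trivial.
\end{thm}

We use the notion of almost minimizer from \cite{DS}.

\begin{defn}
A nonnegative $u\in H^1(\Omega)$ is an {\it almost minimizer} with constant $\kappa$ and exponent $\beta$ if
$$E(u,B_r(X))\le(1+\kappa r^\beta)E(v,B_r(X))$$
whenever $\overline{B_r(X)}\subset\Omega$ and $v-u\in H^1_0(B_r(X))$.
\end{defn}

The main theorem improves both the dimension and the exponent in \cite[Theorem 1.3]{DS}.

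\begin{thm}\label{main}
Let $u$ be an almost minimizer in $B_1$ with exponent $\beta\in(0,2)$. Then $F(u)$ is locally a $C^{1,\beta/2}$ hypersurface outside a relatively closed set $\Sigma(u)$. The set $\Sigma(u)$ is empty if $n\le3$, locally finite if $n=4$, and has Hausdorff dimension at most $n-4$ if $n\ge5$.
\end{thm}

The exponent $\beta/2$ is the one found by Tamanini \cite{Ta} for the perimeter. It cannot be improved.

\begin{prop}\label{sharp}
Let $\beta\in(0,2)$. Every $C^{1,\beta/2}$ hypersurface of $\R^n$ is locally the free boundary of an almost minimizer with exponent $\beta$.
\end{prop}

We do not claim that $n-4$ is optimal. The conjecture in \cite{FR} would give $n-7$, and we leave the dimensions $n=4,5,6$ open.

To prove Theorem \ref{cone} we work with the trace $g=u(\cdot,0)$. We use a stability inequality in the spirit of Sternberg and Zumbrun \cite{SZ}. Its kernels are explicit, whereas the kernel in the stability condition of \cite{FR} depends on the Green function of $\{g>0\}$. The test function is
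$$\Big(|\nabla g|-\frac75\,\bar\nu\cdot\nabla g\Big)^+,$$
where $\bar\nu$ is an average of the normals to the level sets of $g$. The closest earlier arguments are those of Tsiamis \cite{Ts} and Thompson \cite{Th} for stable nonlocal minimal cones in $\R^3$. They test with $1-a\cdot\nu$, and Thompson takes $a=\bar\nu$ and bounds the resulting potential term pointwise by the nonlocal curvature. In our problem the area measure is replaced by $|\nabla g|\,dx$, and the main point is to find a pointwise bound for this measure (Lemma \ref{key}). We obtain it from an explicit matrix-valued calibration.

The stability inequality is derived in Section 2. In Section 3 we state the pointwise bound and deduce Theorem \ref{cone}, and in Section 4 we prove the bound. Section 5 concerns the optimal exponent and is independent of Sections 2--4. The proof of Theorem \ref{main} is completed in Section 6.

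\section{A stability inequality for minimal cones}

In Sections 2--4, $n=3$ and $u$ is a minimal cone.

\smallskip

{\bf Notation.} We write $S$ for the unit sphere of $\R^3$ and $m$ for the uniform probability measure on $S$. For $\omega,x\in S$ we set
$$r=|x-\omega|,\qquad c=\omega\cdot x=1-\frac{r^2}2,\qquad s=\sqrt{1-c^2},$$
$$K=\frac2{r^3},\qquad J=\frac1r-\frac5{16}.$$
Since $r\le2$, we have $K\ge1/4$ and $J>0$. We also set
$$g=u(\cdot,0),\quad \Omega^+=\{g>0\},\quad V=\nabla g,\quad \rho=|V|,\quad \nu=V/\rho\ \text{ in }\Omega^+.$$

\subsection{Basic properties}
Off the plane $\{y=0\}$ the function $u$ is harmonic and has sublinear growth. So it is the even Poisson extension of $g$, and $(-\Delta)^{1/2}g=0$ in $\Omega^+$. Euler's identity gives $x\cdot V=g/2$. Hence $\nu$ is well defined, and
\begin{equation}\label{euler}
x\cdot\nu(x)>0\quad\text{in }\Omega^+.
\end{equation}

The singular set of $F(u)$ is dilation invariant and has dimension $0$ by \cite[Theorem 1.1]{DS1}. Thus $F(u)\setminus\{0\}$ is regular, and it is $C^\infty$ by \cite{DS2}. If a function is $1/2$-harmonic on one side of a $C^\infty$ hypersurface and vanishes on the other, then it equals $d^{1/2}h$, where $d$ is the distance to the hypersurface and $h$ is smooth up to the boundary \cite{AR}. For $g$, the free boundary condition says that $h=1$ on $F(u)\setminus\{0\}$. From $V=d^{-1/2}(\frac12h\nabla d+d\nabla h)$ we see that
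$$\nu\in C^\infty(\overline{\Omega^+}\setminus\{0\}),\qquad g\in W^{1,1}_{loc}(\R^3),\qquad \rho\in L^{3/2}(S).$$
In particular $\iint\rho(\omega)\rho(x)J\,dm\,dm<\infty$, by Young's inequality.

\subsection{The inequality}

\begin{prop}\label{stab}
Let $H:\R^3\to[0,\infty)$ be convex, positively $1$-homogeneous and smooth away from the origin. Set
$$\mathsf d(\omega,x):=H(V(x))-\nabla H(V(\omega))\cdot V(x)\ge0,\qquad\omega\in\Omega^+,$$
and $\mathsf d=0$ if $\omega\notin\Omega^+$. Then
$$\iint_{S\times S}H(V(\omega))\,\mathsf d(\omega,x)\,K\,dm\,dm\le\frac14\iint_{S\times S}H(V(\omega))H(V(x))\,J\,dm\,dm.$$
\end{prop}

\begin{proof}
{\it Step 1: domain variations.} Let $\mathcal K(z)=\pi^{-2}|z|^{-4}$ be the kernel of $(-\Delta)^{1/2}$ in $\R^3$, and
$$\langle\varphi,\psi\rangle:=\frac12\iint(\varphi(x)-\varphi(x'))(\psi(x)-\psi(x'))\,\mathcal K(x-x')\,dx\,dx'.$$
Let $\varphi\in H^{1/2}(\R^3)$ have compact support. We add to $u$ the even Poisson extension of $\varphi$, cut off at a radius $R$, and let $R\to\infty$. Minimality gives
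\begin{equation}\label{nl}
\langle\varphi,\varphi+2g\rangle+\frac\pi4\int\big(\chi_{\{g+\varphi>0\}}-\chi_{\{g>0\}}\big)\,dx\ge0.
\end{equation}
For $\xi\in C_c^\infty(\R^3;\R^3)$ with flow $\Phi_t$, put $\varphi_t=g\circ\Phi_t-g$ and let $j_\xi(t)$ be the left side of \eqref{nl} for $\varphi=\varphi_t$. We will see that $j_\xi$ is $C^2$. Since $j_\xi$ has a minimum at $0$ for every $\xi$,
$$L[j]:=j_\xi''(0)+j'_{\xi\dv\xi}(0)\ge0.$$

Write $\mathcal K=\mathcal K_\ell+\mathcal K^\ell$ with $\mathcal K_\ell(z)=\mathcal K(z)\zeta(|z|/\ell)$, where $\zeta$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Accordingly $j=j^1+j^2+j^3$, where $j^1$ is the contribution of $\mathcal K_\ell$ and
$$j^2=\int(G\circ\Phi_t-G)\,dx,\quad G:=\|\mathcal K^\ell\|_{L^1}\,g^2+\frac\pi4\chi_{\{g>0\}},$$
$$j^3=-\int\varphi_t\ \mathcal K^\ell*(\varphi_t+2g)\,dx.$$

After a change of variables, $j^1$ is the integral of $\frac12(g(x)-g(x'))^2$ against
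$$\mathcal K_\ell\big(\Phi_{-t}(x)-\Phi_{-t}(x')\big)\det D\Phi_{-t}(x)\det D\Phi_{-t}(x')-\mathcal K_\ell(x-x').$$
This expression is supported in a fixed bounded set, within $\{|x-x'|\le C\ell\}$, and its first two $t$-derivatives are bounded by $C|x-x'|^{-4}$. As $g\in H^{1/2}_{loc}$, it follows that $j^1$ is $C^2$ and $L[j^1]\to0$ as $\ell\to0$.

The terms $j^2$, $j^3$ can be differentiated by viewing $G\circ\Phi_t-G$ and $\varphi_t$ as smooth curves of compactly supported distributions. We find that $L[j^2]$ is the integral of $\dv(\xi\,(\xi\cdot\nabla G))$, which is $0$. Similarly, with $\phi:=\xi\cdot V$,
$$L[j^3]=-2\int\phi\ \mathcal K^\ell*\phi-2\int\dv(\phi\,\xi)\ \mathcal K^\ell*g=2\int\phi\,\big(\xi\cdot(\mathcal K^\ell*V)-\mathcal K^\ell*\phi\big).$$
Therefore
\begin{equation}\label{second}
\lim_{\ell\to0}\iint\phi(x)\big(\xi(x)\cdot V(x')-\phi(x')\big)\mathcal K^\ell(x-x')\,dx\,dx'\ge0.
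\end{equation}

Given $\eta\in C_c^\infty(\R^3\setminus\{0\})$, take for $\xi$ a smooth extension of $\eta\,\nabla H(\nu)$. Then $\phi=\eta H(V)$, and $\xi(x)\cdot V(x')=\eta(x)\big(H(V(x'))-\mathsf d(x,x')\big)$ for $x\in\Omega^+$. We symmetrize in \eqref{second} the part without $\mathsf d$ and use monotone convergence:
\begin{equation}\label{sz}
\iint\eta(x)^2H(V(x))\,\mathsf d(x,x')\,\mathcal K\le\frac12\iint H(V(x))H(V(x'))(\eta(x)-\eta(x'))^2\,\mathcal K.
\end{equation}

{\it Step 2: reduction to the sphere.} As in \cite{CCS,Ts,Th}, we choose a radial $\eta$ which nearly saturates Hardy's inequality. Write the two points as $e^a\omega$ and $e^{a+t}x$ with $\omega,x\in S$. Let $\eta(e^a\omega)=e^{-a/2}\psi(a/R)$, where $\psi\in C_c^\infty(\R)$ and $\int\psi^2=1$. The two factors of degree $-1/2$ in \eqref{sz}, together with $\mathcal K\,dx\,dx'$, produce a constant multiple of the measure
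$$e^{a+t/2}(w^2+r^2)^{-2}\,da\,dt\,dm\,dm,\qquad w:=2\sinh(t/2).$$
On the left, integration in $a$ gives $Re^{t/2}$, which can be replaced by its even part $R\cosh\frac t2$. On the right it gives
\begin{align*}
\frac12\int\Big(e^{t/4}\psi\big(\tfrac aR\big)-e^{-t/4}\psi\big(\tfrac{a+t}R\big)\Big)^2da
&=R\big(\cosh\tfrac t2-1\big)+\frac12\int\Big(\psi\big(\tfrac aR\big)-\psi\big(\tfrac{a+t}R\big)\Big)^2da\\
&\le(R+C/R)\big(\cosh\tfrac t2-1\big).
\end{align*}
We multiply by $4/(\pi R)$ and let $R\to\infty$. Since $dw=\cosh\frac t2\,dt$, the kernel on the left is $\frac4\pi\int_\R(w^2+r^2)^{-2}dw=K$. Since $\cosh\frac t2\le1+w^2/8$, the kernel on the right is at most
$$\frac4\pi\int_\R\frac{w^2\,dw}{(w^2+8)(w^2+r^2)^2}=\frac2{r(r+\sqrt8)^2}\le\frac J4.$$
The last inequality says that the convex function $8(r+\sqrt8)^{-2}$ lies below $1-5r/16$ on $[0,2]$, and it is enough to check it at $r=0$ and $r=2$.
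\end{proof}

\section{Minimal cones in dimension three}

The inequalities in this section and the next are homogeneous in $g$, so we multiply $g$ by a constant to have $\int_S\rho\,dm=1$. Put $\bar\nu:=\int_SV\,dm$, so that $|\bar\nu|\le1$. For $\omega\in S\cap\Omega^+$ define $\theta(\omega):=\nu(\omega)\cdot\bar\nu$ and
$$\mathcal I(\omega):=\int_SJ\,\rho(x)\,dm(x),\qquad\mathcal D(\omega):=\int_SK\,\big(\rho(x)-\nu(\omega)\cdot V(x)\big)\,dm(x).$$
Both are finite, because $V$ is smooth and nonzero near $\omega$.

\begin{lem}[Calibration]\label{key}
At every $\omega\in S\cap\Omega^+$ we have
\begin{equation}\label{keyeq}
\delta\,\mathcal I\le\mathcal D+b_0+b_1\theta
\end{equation}
when $(\delta,b_0,b_1)$ is any of the triples
$$\mathbf t_0=\Big(0,-\frac14,\frac14\Big),\qquad\mathbf t_1=\Big(\frac14,-\frac3{64},\frac9{16}\Big),\qquad\mathbf t_2=\Big(\frac35,\frac{13}{16},\frac65\Big).$$
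\end{lem}

We postpone the proof, and show first that the lemma gives the classification.

\begin{proof}[Proof of Theorem \ref{cone}]
Let $f:=(1-\frac75\theta)^+$ on $S\cap\Omega^+$, and $f:=0$ elsewhere on $S$. We claim that
\begin{equation}\label{strict}
\frac f4\,\mathcal I<\mathcal D\qquad\text{wherever }f>0.
\end{equation}
If $0\le\theta<5/7$, we combine \eqref{keyeq} for $\mathbf t_1$ and $\mathbf t_0$ with weights $1-\frac75\theta$ and $\frac75\theta$:
$$\frac f4\,\mathcal I-\mathcal D\le\Big(1-\frac75\theta\Big)\Big(\frac9{16}\theta-\frac3{64}\Big)-\frac7{20}\theta(1-\theta)=-\frac{15-89\theta+140\theta^2}{320}.$$
If $-1\le\theta\le0$, we combine $\mathbf t_1$ and $\mathbf t_2$ with weights $1+\theta$ and $-\theta$:
$$\frac f4\,\mathcal I-\mathcal D\le(1+\theta)\Big(\frac9{16}\theta-\frac3{64}\Big)-\theta\Big(\frac{13}{16}+\frac65\theta\Big)=-\frac{15+95\theta+204\theta^2}{320}.$$
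Both quadratics have negative discriminant, which proves \eqref{strict}.

Let $H_0(p)=|p|-\frac75\bar\nu\cdot p$ and $H_\eps=\frac12\big(H_0+\sqrt{H_0^2+\eps^2|p|^2}\big)$. The function $a+\sqrt{a^2+b^2}$ is convex, and nondecreasing in $a\in\R$ and in $b\ge0$. Hence Proposition \ref{stab} applies to $H_\eps$. As $\eps\to0$ we have $H_\eps(V)\to f\rho$. Where $f(\omega)>0$, the function $\mathsf d(\omega,x)$ tends to
$$H_0(V(x))^+-\Big(\nu(\omega)-\frac75\bar\nu\Big)\cdot V(x)\ \ge\ \rho(x)-\nu(\omega)\cdot V(x).$$
By Fatou's lemma, dominated convergence, and $2f(\omega)f(x)\le f(\omega)^2+f(x)^2$,
$$\int_Sf\rho\,\mathcal D\,dm\le\frac14\iint(f\rho)(\omega)\,(f\rho)(x)\,J\,dm\,dm\le\frac14\int_Sf^2\rho\,\mathcal I\,dm<\infty.$$
In view of \eqref{strict}, $f\equiv0$. Thus $\nu\cdot\bar\nu\ge5/7$ in $\Omega^+$. Then $g$ is monotone in an open cone of directions, and $F(u)$ is a Lipschitz graph.

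Minimizers are viscosity solutions, and Lipschitz free boundaries of viscosity solutions are $C^{2,\alpha}$ \cite[Theorem 1.2]{DS1}. So the cone $F(u)$ is a hyperplane. Being positive, homogeneous and harmonic outside a half-hyperplane on which it vanishes, $u$ is a multiple of a trivial cone. The free boundary condition forces the multiple to be $1$.
\end{proof}

\section{Proof of the Calibration Lemma}

For $\mathbf t_0$ the inequality \eqref{keyeq} follows from $K\ge1/4$. For the other two triples we use that $V$ is a gradient, that $(-\Delta)^{1/2}g(\omega)=0$, and \eqref{euler}. The point $\omega\in S\cap\Omega^+$ is fixed throughout. Singular integrals over $S$ are understood as limits of the integrals over $\{r>\eps\}$.

\subsection{Three identities}
Let $A=A(x)$ be the antisymmetric matrix
$$Ap:=(\omega\cdot p)\,x-(x\cdot p)\,\omega,$$
whose eigenvalues are $0$ and $\pm is$. Define
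\begin{gather*}
M_1=cI-A,\qquad M_2=\frac{1-r^2}{2r}\,I-\frac{1+r^2}{r^3}\,A,\\
M_3=(3r-r^3)I+\Big(\frac3r-2r\Big)A+\frac2{r^3}A^2.
\end{gather*}

\begin{lem}\label{id}
We have
$$\int_SM_1V\,dm=\frac\omega2\int_Sg\,dm,\qquad\int_SM_2V\,dm=\int_SM_3V\,dm=0.$$
\end{lem}

\begin{proof}
Let $M=a_0I+a_1A+a_2A^2$, where the $a_i$ are functions of $c$. A prime denotes $\frac d{dc}=-\frac1r\frac d{dr}$. For $e\in\R^3$ put $\Xi=M^Te$. On $S$ we have $V=\nabla_Sg+\frac12gx$. Integration by parts therefore turns $\Xi\cdot V$ into $g\,(\frac52x\cdot\Xi-\dv_S\Xi)$, where $\dv_S$ is the tangential divergence, so that $\dv_Sx=2$. Using $\nabla_Sc=\omega-cx$ and $\nabla_S(e\cdot x)=e-(e\cdot x)x$, we obtain
\begin{equation}\label{parts}
\int_{\{r>\eps\}}MV\,dm=\int_{\{r>\eps\}}g\,(\mathcal X\,x+\mathcal Y\,\omega)\,dm+\frac1{4\pi}\oint_{\{r=\eps\}}g\,\big((a_0-s^2a_2)\mathbf n+sa_1x\big),
\end{equation}
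where $\mathbf n=(\omega-cx)/s$ and
\begin{align*}
\mathcal X&=\tfrac52a_0+ca_0'+\tfrac72ca_1-s^2a_1'+\tfrac32(3c^2-1)a_2-cs^2a_2',\\
\mathcal Y&=-a_0'-\tfrac32a_1-3ca_2+s^2a_2'.
\end{align*}
Substituting $c=1-r^2/2$ and $s^2=r^2-r^4/4$, we find that $\mathcal X=0$ for all three matrices, while $\mathcal Y$ equals $1/2$ for $M_1$, $r^{-3}+r^{-1}$ for $M_2$, and $0$ for $M_3$.

Since $g$ is smooth near $\omega$, we have $\oint g\,\mathbf n=O(\eps^2)$ and $\oint g\,x=O(\eps)$. So the boundary term tends to $0$ for $M_1$ and $M_3$, and these two identities follow.

For $M_2$ write $g=\tilde g+g(\omega)|x|^{1/2}$. The average of $M_2x$ on a circle $\{r=\text{const}\}$ is $(ca_0-s^2a_1)\omega=\frac3{2r}\omega$, and $\int_Sr^{-1}dm=1$. Hence the radial part contributes $\frac34g(\omega)\omega$. For $\tilde g$ we use \eqref{parts}. Now $\oint\tilde g\,\mathbf n=O(\eps^2)$ and $\oint\tilde g\,x=O(\eps^3)$, so the boundary term again tends to $0$. Thus
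\begin{equation}\label{M2}
\int_SM_2V\,dm=\Big(\frac34g(\omega)+\int_S\tilde g\,(r^{-3}+r^{-1})\,dm\Big)\omega.
\end{equation}
In $\R^3$ one has $(-\Delta)^{1/2}|x|^{1/2}=-\frac32|x|^{-1/2}$, hence $(-\Delta)^{1/2}\tilde g(\omega)=\frac32g(\omega)$. On the other hand $\tilde g$ vanishes on the ray through $\omega$. In polar coordinates, with $w=2\sinh\frac t2$ and $\cosh\frac{3t}2=(1+w^2)\cosh\frac t2$,
$$(-\Delta)^{1/2}\tilde g(\omega)=-\frac4\pi\int_S\tilde g\int_\R\frac{1+w^2}{(w^2+r^2)^2}\,dw\,dm=-2\int_S\tilde g\,(r^{-3}+r^{-1})\,dm.$$
So the right side of \eqref{M2} vanishes.
\end{proof}

\subsection{Reduction to a matrix inequality}
Given $(\delta,b_0,b_1)$ and $\lambda,\gamma\ge0$, let
$$T:=(K-b_1)I+\lambda M_1-2\delta M_2+\gamma M_3.$$
Suppose that its operator norm satisfies
\begin{equation}\label{norm}
\|T\|\le K-\delta J+b_0\qquad\text{for }0<r\le2.
\end{equation}
Then $\nu(\omega)\cdot TV\le(K-\delta J+b_0)\rho$. We integrate over $\{r>\eps\}$, let $\eps\to0$ and use Lemma \ref{id}:
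$$\delta\,\mathcal I+\frac\lambda2\,(\nu(\omega)\cdot\omega)\int_Sg\,dm\le\mathcal D+b_0+b_1\theta.$$
By \eqref{euler} this implies \eqref{keyeq}. It remains to choose $\lambda,\gamma$ so that \eqref{norm} holds.

\subsection{The matrix inequality holds}
A real polynomial in $A$ is a normal matrix, so its norm is the largest modulus of its eigenvalues. The table lists the eigenvalue corresponding to $A=0$, and the one corresponding to $A=is$ multiplied by the unit complex number $c+is$.
$$\renewcommand{\arraystretch}{1.6}
\begin{array}{c|cccc}
&I&M_1&M_2&M_3\\\hline
A=0&1&c&\frac{1-r^2}{2r}&3r-r^3\\
A=is&c+is&1&\frac3{2r}-i\frac s{r^3}&\frac{3r}2-\frac2r+i\frac sr
\end{array}$$
Put $r=2z$, so that $z\in(0,1]$ and $s^2=4z^2(1-z^2)$. Denote by $\mathsf a$ and $\mathsf p+is\,\mathsf q$ the two entries for the matrix $4z^3T$, and let $\mathsf k=4z^3(K-\delta J+b_0)$. Then \eqref{norm} is equivalent to
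\begin{equation}\label{three}
\mathsf k-\mathsf a\ge0,\qquad\mathsf k+\mathsf a\ge0,\qquad\mathsf D:=\mathsf k^2-\mathsf p^2-4z^2(1-z^2)\mathsf q^2\ge0.
\end{equation}
In what follows, every quadratic in square brackets has negative discriminant and is therefore positive.

\medskip

{\it Case 1: the triple $\mathbf t_1$.} Take $\lambda=1/8$ and $\gamma=1/32$. Then
\begin{align*}
8\mathsf k&=8-4z^2+z^3,&8\mathsf a&=8-4z^2-14z^3+22z^4-8z^5-8z^6,\\
16\mathsf q&=20+z^2-36z^3,&8\mathsf p&=8-29z^2-14z^3+3z^4+36z^5.
\end{align*}
The inequalities \eqref{three} follow from
\begin{align*}
8(\mathsf k-\mathsf a)&=z^3\big([13-16z+8z^2]+2(1+z)(2z-1)^2\big),\\
8(\mathsf k+\mathsf a)&=(1-z)(16+16z+8z^2-5z^3+17z^4+9z^5)+z^6,\\
64z^{-3}\,\mathsf D&=240-513z+44z^2+18z^3+804z^4-296z^5-288z^6\\
&=9z^6+(1-z)\big((23+11z)(5z^2-2)^2+[148-317z+231z^2]\\
&\hspace{6.2cm}+9z^3+18z^4+22z^5\big).
\end{align*}

{\it Case 2: the triple $\mathbf t_2$.} Take $\lambda=1/2$ and $\gamma=1/5$. Then
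\begin{align*}
5\mathsf k&=5-6z^2+20z^3,&5\mathsf a&=5-6z^2-14z^3+48z^4-20z^5-32z^6,\\
5\mathsf q&=8+2z^2-24z^3,&5\mathsf p&=5-32z^2-14z^3+12z^4+48z^5.
\end{align*}
The inequalities \eqref{three} follow from
\begin{align*}
5(\mathsf k-\mathsf a)&=z^3\big([34-48z+20z^2]+32z^3\big),\\
5(\mathsf k+\mathsf a)&=(1-z)(10+10z-2z^2+4z^3+52z^4+32z^5),\\
\tfrac{25}4z^{-2}\,\mathsf D&=1+85z-245z^2-20z^3+271z^4+564z^5-272z^6-384z^7\\
&=(1-z)\big(1+41z(4z^2-1)^2+z[45-159z+149z^2]+92z^4+384z^6\big).
\end{align*}
This completes the proof of Lemma \ref{key}. \qed

\section{Optimal regularity of flat free boundaries}

From now on $n$ is arbitrary. The letters $r,\rho$ denote radii, and $c,C$ denote positive constants. We write
$$U_{\nu,b}(X)=U(x\cdot\nu+b,y),\qquad U_b=U_{e_n,b},\qquad u_{x_0,r}(X)=r^{-1/2}u(x_0+rX).$$

\subsection{Known results}\label{known}
We use the following facts. ``Even'' means even in $y$.

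\smallskip

(a) \cite[Section 2]{DS} Let $u$ be an almost minimizer, let $x_0$ range in a compact subset of $F(u)$, and let $r$ be small. Then $u_{x_0,r}$ has bounded energy and bounded $C^{0,1/2}$ norm in $B_2$, and $\max_{B_\rho}u_{x_0,r}\ge c\rho^{1/2}$ for $\rho\le1$. Every blow-up sequence at $x_0$ has a subsequence converging locally uniformly to a minimal cone, and the free boundaries converge as well.

(b) \cite[Theorem 3.1]{DS} If an almost minimizer in $B_1$ with bounded $C^{0,1/2}$ norm has a small constant $\kappa$ and is uniformly close to $U_0$, then its free boundary is a $C^1$ hypersurface in $B_{1/2}$.

(c) \cite[Theorem 6.1]{DR} There are $\bar\eps,\bar\eta>0$, depending on $n$, with the following property. If $w$ is an even minimizer and $U_a\le w\le U_b$ in $B_\rho(X)$ with $b-a\le\bar\eps\rho$, then $U_{a'}\le w\le U_{b'}$ in $B_{\bar\eta\rho}(X)$ with $b'-a'\le(1-\bar\eta)(b-a)$.

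(d) \cite[Lemma 3.2, iterated]{DS} Let $\alpha'\in(0,1)$. Let $w$ be an even minimizer with $0\in F(w)$ and $U_{-\eps}\le w\le U_\eps$ in $B_1$, where $\eps\le\eps_0(n,\alpha')$. Then for each $\rho\le1$ there is a unit vector $\nu$ such that $U_{\nu,-h}\le w\le U_{\nu,h}$ in $B_\rho$, with $h=C(n,\alpha')\,\eps\rho^{1+\alpha'}$.

\smallskip

We call $x_0\in F(u)$ {\it regular} if some blow-up at $x_0$ is trivial, and we let $\Sigma(u)$ be the set of the remaining free boundary points. By (a) and (b), $x_0$ is regular exactly when $F(u)$ is $C^1$ near $x_0$. In particular $\Sigma(u)$ is relatively closed.

\begin{thm}\label{exponent}
If $u$ is an almost minimizer with exponent $\beta\in(0,2)$, then $F(u)$ is $C^{1,\beta/2}$ near each regular point.
\end{thm}

An energy error $\sigma$ controls the uniform distance to a minimizer only by a small power of $\sigma$. We avoid this loss by measuring flatness in $L^1$. We will use that, on bounded sets,
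\begin{equation}\label{Ut}
c|y|\le U_t(t,y)\le|y|^{-1/2}.
\end{equation}

\subsection{Two lemmas}

\begin{lem}[Replacement by a minimizer]\label{replace}
Assume that $E(u,B_2)\le E(v,B_2)+\sigma$ for all $v\in u+H_0^1(B_2)$. Let $w$ minimize $E(\cdot,B_1)$ in $u+H_0^1(B_1)$. Then $\|u-w\|_{L^1(B_1)}\le C(n)\sqrt\sigma$.
\end{lem}

\begin{proof}
Extend $w$ by $u$ to $B_2$, and let $E_0$ be the minimum of $E=E(\cdot,B_2)$ in $u+H_0^1(B_2)$. The functions $v_1=\max\{u,w\}$ and $v_2=\min\{u,w\}$ satisfy
$$E(v_1)+E(v_2)=E(u)+E(w)\le2E_0+2\sigma,$$
so $E(v_i)\le E_0+2\sigma$. Let $\varphi=(|y|+y^2)\zeta$, where $\zeta\in C_c^\infty(B_2)$ equals $1$ in $B_1$. Adding $t\varphi$ does not change the trace on $\{y=0\}$. Since $E(v_i+t\varphi)\ge E_0$ for all $t$, we get $|\int\nabla v_i\cdot\nabla\varphi|\le C\sqrt\sigma$. Now $v_1-v_2=|u-w|\in H_0^1(B_1)$, and $\Delta\varphi\ge2$ in $B_1$ in the sense of distributions. Hence
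$$2\int_{B_1}|u-w|\le-\int\nabla(v_1-v_2)\cdot\nabla\varphi\le C\sqrt\sigma.$$
\end{proof}

\begin{lem}[Flatness in $L^1$]\label{L1}
Let $w\ge0$ be an even minimizer in $B_1$ with $\|w-U_0\|_{L^1(B_1)}\le\eps\le\eps_0(n)$. Then $U_{-\Lambda\eps}\le w\le U_{\Lambda\eps}$ in $B_{1/8}$, with $\Lambda=\Lambda(n)$.
\end{lem}

\begin{proof}
For $y\ne0$ define $\tau(X)$ by $w(X)=U(x_n+\tau(X),y)$. Since $w$ is subharmonic, it is locally bounded by a universal constant. By the H\"older estimate and the compactness theorem of \cite[Section 3]{DS1}, as $\eps_0\to0$ the function $w$ tends to $U_0$ locally uniformly, and the zero sets converge. By \cite[Lemma 5.3]{DR}, these two properties trap $w$ between small translates of $U_0$. So, for any prescribed $\tau_0>0$, we may assume that $|\tau|\le\tau_0$ in $B_{1/4}$.

\smallskip

{\it Claim.} Let $h=|\tau(X)|>0$ and $\rho=C_1\big(h+(\eps/h)^{1/(n+2)}\big)$, with $C_1(n)$ large. If $B_\rho(X)\subset B_{1/4}$, then $|\tau|>2h$ somewhere in $B_\rho(X)$.

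\smallskip

Otherwise $U_{-2h}\le w\le U_{2h}$ in $B_\rho(X)$. Fix $k$ with $4(1-\bar\eta)^k\le1/2$. For $C_1$ large we can apply (c) $k$ times. The oscillation of $\tau$ in $B_{\bar\eta^k\rho}(X)$ is then at most $h/2$, so $|\tau|\ge h/2$ there. By \eqref{Ut},
$$\eps\ge ch\rho^{n+2}\ge cC_1^{n+2}\eps,$$
which is false for $C_1$ large. The claim is proved.

Suppose that $|\tau(X_0)|>\Lambda\eps$ at some $X_0\in B_{1/8}$. Repeated use of the claim gives points $X_j$ along which $|\tau|$ at least doubles. The corresponding radii add up to at most $C(\tau_0+\Lambda^{-1/(n+2)})$. This is less than $1/8$ for $\tau_0$ small and $\Lambda$ large, so the construction never stops. This contradicts $|\tau|\le\tau_0$.
\end{proof}

\subsection{Proof of Theorem \ref{exponent}}
Let $0$ be a regular point, $\alpha=\beta/2$, and fix $\alpha'\in(\alpha,1)$. Below, $x_0\in F(u)$ is close to $0$ and $r$ is small. By (a), $u_{x_0,r}$ satisfies the hypothesis of Lemma \ref{replace} with $\sigma=Cr^\beta$.

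If $v=v^e+v^o$ is the decomposition into even and odd parts, then $E(v)=E(v^e)+\int|\nabla v^o|^2$. So the even part of $u_{x_0,r}$ satisfies the same hypothesis, with the same $\sigma$. It also has the same free boundary and obeys the bounds in (a). We replace $u$ by its even part and define
$$\mathbf e(x_0,r):=\inf_{|\nu|=1,\ b\in\R}\|u_{x_0,r}-U_{\nu,b}\|_{L^1(B_1)}.$$
Choose $(\nu,b)$ attaining the infimum up to an error $r^\alpha$, and let $\eta\in(0,1/100)$.

If $\mathbf e(x_0,r)$ and $r$ are small, depending on $\eta$, then $|b|\le\eta$. Indeed, by (a), a limit of such rescalings vanishes at $0$ and is not identically zero near $0$. If it is also an $L^1$ limit of functions $U_{\nu,b}$, this forces $b\to0$.

Let $w$ be a minimizer in $B_1$ with the boundary values of $u_{x_0,r}$. It is even and nonnegative, and Lemma \ref{replace} gives
$$\|w-U_{\nu,b}\|_{L^1(B_1)}\le\eps:=\mathbf e(x_0,r)+Cr^\alpha.$$
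We apply Lemma \ref{L1} in $B_{1/2}(-b\nu)$. It shows that $U_{\nu,b-C\eps}\le w\le U_{\nu,b+C\eps}$ in $B_{1/16}(-b\nu)$. In particular there is $x_1\in F(w)$ with $|x_1+b\nu|\le C\eps\le\eta$. Next we apply (d), rescaled to $B_{1/32}(x_1)$, and read its conclusion in $B_{3\eta}(x_1)\supset B_\eta$. With \eqref{Ut} this gives $\nu',b'$ such that
$$\|w-U_{\nu',b'}\|_{L^1(B_\eta)}\le C_2\,\eps\,\eta^{n+\frac32+\alpha'},\qquad C_2=C_2(n,\alpha').$$
Using Lemma \ref{replace} once more and rescaling,
$$\mathbf e(x_0,\eta r)\le C_2\eta^{\alpha'}\mathbf e(x_0,r)+C(\eta)r^\alpha.$$

Fix $\eta$ with $C_2\eta^{\alpha'}\le\eta^\alpha/2$. Since $0$ is regular, there is $r_0$ such that $r_0$ and $\mathbf e(0,r_0)$ are as small as we wish. By continuity, $\mathbf e(x_0,r_0)$ is also small for $x_0$ near $0$. The smallness is preserved by the last inequality, and iteration yields
$$\mathbf e(x_0,r)\le Cr^\alpha\qquad\text{for all }r\le r_0\text{ and all }x_0\in F(u)\text{ near }0.$$

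In the original variables, the affine function $\ell_{x_0,r}(x)=\nu\cdot(x-x_0)+rb$ satisfies
$$\int_{B_r(x_0)}|u-U(\ell_{x_0,r},y)|\,dX\le Cr^{n+\frac32+\alpha}.$$
By the lower bound in \eqref{Ut}, two such functions, associated with nested balls of radii comparable to $r$, differ by at most $Cr^{1+\alpha}$ on these balls. Summing over dyadic radii, we find a unit vector $\nu(x_0)$ with $|\ell_{x_0,r}-\nu(x_0)\cdot(x-x_0)|\le Cr^{1+\alpha}$ in $B_r(x_0)$. If $\bar x\in F(u)$ and $r=|\bar x-x_0|$, the comparison of $B_r(x_0)\subset B_{2r}(\bar x)$ gives
$$|\nu(x_0)\cdot(\bar x-x_0)|\le Cr^{1+\alpha},\qquad|\nu(\bar x)-\nu(x_0)|\le Cr^\alpha.$$
So $\nu$ is the normal of the $C^1$ hypersurface $F(u)$, and it is of class $C^{0,\alpha}$. \qed

\subsection{Proof of Proposition \ref{sharp}}
Let $\alpha=\beta/2$ and let $\Gamma$ be a $C^{1,\alpha}$ hypersurface through $0$. By Whitney's extension theorem there is $\tau\in C^{1,\alpha}$ near $0$ such that, on $\Gamma$, $\tau=0$ and $\nabla\tau$ is the unit normal. In a small ball we have $\{\tau=0\}=\Gamma$ and
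$$\tfrac12\le|\nabla\tau|\le2,\qquad\big||\nabla\tau|^2-1\big|\le C|\tau|^\alpha.$$
Let $u(X)=U(\tau(x),y)$, so that $F(u)=\Gamma$. It suffices to prove that
\begin{equation}\label{goal}
E(u,B)-E(v,B)\le Cr^{2\alpha}\int_B|\nabla u|^2
\end{equation}
for every ball $B=B_r(x_0,y_0)$ near $0$ and every $v\in u+H_0^1(B)$. We may assume that $v$ is bounded and nonnegative. Put
$$\tau_0=\tau(x_0),\qquad e=\nabla\tau(x_0)/|\nabla\tau(x_0)|,\qquad d=|(\tau_0,y_0)|.$$

{\it Case 1: $d\le10r$.} We use the Weierstrass calibration given by the translates of $U$ (see \cite{CEF} for this method in the fractional setting). For $y>0$ and $p\ge0$ let
$$G(p,y)=\frac{(2p^3e,\ py)}{4p^4+y^2},\qquad P(p,y)=\frac14\log(4p^4+y^2),\qquad Q(p,y)=\frac12\arctan\frac{2p^2}y.$$
Direct computation gives $G(U,y)=(U_t\,e,U_y)$ and
$$|\nabla v|^2=|\nabla v-G(v,y)|^2+\p_e[P(v,y)]+\p_y[Q(v,y)].$$
We subtract this from the same identity for $u$ and integrate over $B\cap\{y>h\}$:
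$$\int_{B\cap\{y>h\}}\big(|\nabla u|^2-|\nabla v|^2\big)+\int_{B\cap\{y=h\}}\big(Q(u,h)-Q(v,h)\big)\le\int_BU_t(\tau,y)^2\,|\nabla\tau-e|^2.$$
At almost every $x$ with $v(x,0)=0$ we have $v(x,h)^2\le h\int_0^hv_y^2\,dy=o(h)$. Hence $Q(v,h)\to\frac\pi4\chi_{\{v(\cdot,0)>0\}}$ almost everywhere as $h\to0$, and likewise for $u$. We add the corresponding inequality for $y<0$. Since $|\nabla\tau-e|\le Cr^\alpha$ in $B$, we get \eqref{goal}.

\medskip

{\it Case 2: $d>10r$.} In $B$ the function $u$ lies between the two minimizers
$$U^\pm=U(\tau_0+e\cdot(x-x_0)\pm3r,\,y).$$
Truncating $v$ by $U^\pm$ does not increase its energy, so we may assume that $U^-\le v\le U^+$. On $B\cap\{y=0\}$ the functions $U^\pm$ are either both positive or both zero. So the measure terms for $u$ and $v$ agree, and $\varphi=u-v$ satisfies
$$E(u,B)-E(v,B)=2\int_B\nabla u\cdot\nabla\varphi-\int_B|\nabla\varphi|^2.$$
Let $u_0=U(\tau_0+\nabla\tau(x_0)\cdot(x-x_0),y)$. In $B\setminus\{y=0\}$,
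$$|\nabla u-\nabla u_0|\le Cr^\alpha d^{-1/2},\qquad|\Delta u_0|\le Cd^{\alpha-3/2},\qquad|\nabla u|^2\ge c/d.$$
Moreover, either $u_0$ is smooth in $B$ or $\varphi$ vanishes on $B\cap\{y=0\}$. Integration by parts and the Poincar\'e inequality give
$$\int_B\nabla u\cdot\nabla\varphi\le C\big(r^\alpha+r\,d^{\alpha-1}\big)d^{-1/2}|B|^{1/2}\|\nabla\varphi\|_{L^2}\le Cr^\alpha\|\nabla u\|_{L^2(B)}\|\nabla\varphi\|_{L^2},$$
and \eqref{goal} follows. \qed

\section{The size of the singular set}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Theorem \ref{exponent}, only the statements about $\Sigma(u)$ remain. They follow from Theorem \ref{cone} by Federer's dimension reduction, carried out for this functional in \cite[Section 5]{DS1}. We recall the steps.

By (a) and (b) of Subsection \ref{known}, singular points persist under blow-up: if $u_k\to u_0$ is a blow-up sequence, $x_k\in\Sigma(u_k)$ and $x_k\to\bar x$, then $\bar x\in\Sigma(u_0)$. Moreover, a blow-up of a minimal cone at a singular point $\bar x\ne0$ is constant in the direction of $\bar x$. Its cross-section is a nontrivial minimal cone in one dimension less.

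For $n\le3$ all minimal cones are trivial, by \cite{DS1} and Theorem \ref{cone}. Hence $\Sigma(u)=\emptyset$.

Let $n=4$, and suppose that distinct points $x_k\in\Sigma(u)$ converge to a point $x_0\in B_1$. A blow-up at $x_0$ along the radii $|x_k-x_0|$ is a minimal cone with a singular point on the unit sphere. This gives a nontrivial minimal cone for $n=3$, against Theorem \ref{cone}.

Let $n\ge5$, and suppose that $\mathcal H^d(\Sigma(u))>0$ for some $d>n-4$. We blow up at a point where $\Sigma(u)$ has positive upper $\mathcal H^d_\infty$-density. By the persistence of singular points we obtain a minimal cone $u_0$ with $\mathcal H^d(\Sigma(u_0))>0$. A second blow-up, at such a point of $\Sigma(u_0)\setminus\{0\}$, gives a minimal cone in dimension $n-1$ whose singular set has positive $\mathcal H^{d-1}$ measure. After $n-4$ reductions we reach a minimal cone in dimension $4$ whose singular set has positive $\mathcal H^{d-n+4}$ measure. This contradicts the case $n=4$.
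\end{proof}

\begin{thebibliography}{EKPSS}

\bibitem[AR]{AR} N. Abatangelo, X. Ros-Oton, {\it Obstacle problems for integro-differential operators: higher regularity of free boundaries}, Adv. Math. 360 (2020).

\bibitem[AS]{AS} M. Allen, M. Smit Vega Garcia, {\it Two-phase almost minimizers for a fractional free boundary problem}, arXiv:2308.06357.

\bibitem[CCS]{CCS} X. Cabr\'e, E. Cinti, J. Serra, {\it Stable $s$-minimal cones in $\R^3$ are flat for $s\sim1$}, J. Reine Angew. Math. 764 (2020).

\bibitem[CEF]{CEF} X. Cabr\'e, I. U. Erneta, J.-C. Felipe-Navarro, {\it A Weierstrass extremal field theory for the fractional Laplacian}, Adv. Calc. Var. 17 (2024).

\bibitem[CJK]{CJK} L. Caffarelli, D. Jerison, C. Kenig, {\it Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).

\bibitem[CRS]{CRS} L. Caffarelli, J.-M. Roquejoffre, Y. Sire, {\it Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010).

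\bibitem[DJ]{DJ} D. De Silva, D. Jerison, {\it A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).

\bibitem[DR]{DR} D. De Silva, J.-M. Roquejoffre, {\it Regularity in a one-phase free boundary problem for the fractional Laplacian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012); arXiv:1102.3086.

\bibitem[DS]{DS} D. De Silva, O. Savin, {\it Thin one-phase almost minimizers}, arXiv:1812.03094.

\bibitem[DS1]{DS1} D. De Silva, O. Savin, {\it Regularity of Lipschitz free boundaries for the thin one-phase problem}, J. Eur. Math. Soc. 17 (2015); arXiv:1205.1755.

\bibitem[DS2]{DS2} D. De Silva, O. Savin, {\it $C^\infty$ regularity of certain thin free boundaries}, Indiana Univ. Math. J. 64 (2015).

\bibitem[EKPSS]{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, {\it Minimizers for the thin one-phase free boundary problem}, Comm. Pure Appl. Math. 74 (2021).

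\bibitem[FR]{FR} X. Fern\'andez-Real, X. Ros-Oton, {\it Stable cones in the thin one-phase problem}, arXiv:2009.11626.

\bibitem[JS]{JS} D. Jerison, O. Savin, {\it Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015).

\bibitem[O]{O} OpenAI, {\it The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.

\bibitem[SZ]{SZ} P. Sternberg, K. Zumbrun, {\it Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998).

\bibitem[Ta]{Ta} I. Tamanini, {\it Boundaries of Caccioppoli sets with H\"older-continuous normal vector}, J. Reine Angew. Math. 334 (1982).

\bibitem[Th]{Th} J. Thompson, {\it Stable, $s$-minimal cones in $\R^3$ are flat}, arXiv:2612.44703.

\bibitem[Ts]{Ts} R. Tsiamis, preprint (2026), cited and described as [Tsi26] in \cite{Th}.

\end{thebibliography}

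\end{document}
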